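\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Uniform bounds and decay for periodic gCLM]
{Uniform Bounds and Decay for the Periodic Generalized Constantin--Lax--Majda Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove long-time estimates for large solutions of the periodic generalized
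Constantin--Lax--Majda equation with advection parameter \(a\geq1\). The data
are smooth, have mean zero, and have only simple zeros. No symmetry, sign, or
smallness is assumed. For the De Gregorio equation, \(a=1\), the vorticity is
bounded for all time and does not decay. Asymptotically it is at most an
absolute constant times the largest initial slope at a zero. For every \(a>1\),
the vorticity tends to zero uniformly at an algebraic rate. Both results follow
from a time-independent bound on the Jacobian of the flow, which we obtain from
a Koebe distortion principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large-time behavior of the generalized
Constantin--Lax--Majda (gCLM) equation
\begin{equation}\label{eq:gclm}
 \omega_t+au\omega_x=u_x\omega,\qquad u_x=H\omega,\qquad u(0,t)=0,
 \qquad x\in\T=\mathbb R/(2\pi\mathbb Z),
\end{equation}
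where \(H\) is the periodic Hilbert transform. Hou, Qin, and Song
\cite[Theorem~1.1]{HQS} showed that the datum \(-\sin x\) blows up for every
\(0<a<1\). Computations suggest that for \(a\geq1\) transport controls
stretching over arbitrarily long times: generic solutions keep a finite,
nonzero amplitude when \(a=1\) and decay when \(a>1\) \cite{JSS,LSS}. The
obstacle to a proof is that no coercive conserved quantity is known when the
vorticity changes sign \cite{JSS}. We prove boundedness at \(a=1\) and decay
for \(a>1\) in the following class.

\begin{assumption}[Nondegenerate data]\label{as:data}
The datum \(\omega_0\in C^\infty(\T)\) is real and has mean zero, and
\(\omega_0'\neq0\) on its zero set \(Z\).
\end{assumption}

These data are open and dense among smooth functions of mean zero. Density
follows from the transversality theorem applied to the family
\(\omega_0+s_1\cos x+s_2\sin x\). The size of the datum and the number of its
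zeros are arbitrary.

\subsection{Uniform bounds and decay}

We begin with the De Gregorio equation.

\begin{theorem}[Uniform bounds at \(a=1\)]\label{th:bounded}
Let \(a=1\), and let \(\omega_0\) satisfy Assumption~\ref{as:data}. Then the
solution is global and smooth, and
\(\sup_{t\geq0}\|\omega(t)\|_\infty<\infty\). Moreover,
\begin{equation}\label{eq:bounded}
 0<\liminf_{t\to\infty}\frac1t\int_0^t\|\omega(s)\|_\infty\dd s
 \leq\limsup_{t\to\infty}\|\omega(t)\|_\infty
 \leq C_0\max_{z\in Z}|\omega_0'(z)|,
\end{equation}
where \(C_0\) is an absolute constant.
\end{theorem}

The equilibria \(A\sin x\) show that the last inequality is sharp up to the
value of \(C_0\). Near these equilibria, the limiting amplitude is exactly the
absolute value of the initial slope at one of the zeros
\cite[Theorem~1.1 and Remark~1]{JSS}. Any increase of the advection parameter
changes boundedness into decay.

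\begin{theorem}[Decay for \(a>1\)]\label{th:decay}
Let \(a>1\), and let \(\omega_0\) satisfy Assumption~\ref{as:data}. Then the
solution is global and smooth, and
\begin{equation}\label{eq:decay}
 \|\omega(t)\|_\infty\leq C(1+t)^{-\frac{2a-2}{2a-1}}.
\end{equation}
For all sufficiently large \(t\),
\begin{equation}\label{eq:mean-decay}
 \int_0^t\|\omega(s)\|_{L^1}\dd s\leq C\log t,\qquad
 \int_0^t\|\omega(s)\|_\infty\dd s\geq c\log t.
\end{equation}
The constants \(c,C>0\) depend on \(a\) and \(\omega_0\).
\end{theorem}

Thus the \(L^1\) norm obeys the self-similar rate \(1/t\) after integration in
time, and the supremum norm is never \(o(1/t)\). Since \(-\sin x\) satisfies
Assumption~\ref{as:data}, the blowup theorem of \cite{HQS} completes the
picture for positive \(a\). All solutions in this class are uniformly bounded
if and only if \(a\geq1\), and they all decay if and only if \(a>1\).

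\subsection{The Lagrangian estimate}

Let \(\eta\) be the flow of \(au\), with \(\eta(0,\theta)=\theta\), and let
\(J=\eta_\theta\). We call a zero \(z\in Z\) \emph{persistent} if \(u_x\geq0\)
along its trajectory throughout the lifespan. The set of persistent zeros is
denoted by \(Z_*\).

\begin{theorem}[Time-independent Jacobian bound]\label{th:flow}
Let \(a\geq1\), and let \(\omega_0\) satisfy Assumption~\ref{as:data}. Then
the solution is global, \(Z_*\neq\emptyset\), and for all \(t\geq0\),
\begin{equation}\label{eq:jacobian}
 J(t,\theta)\leq\frac{C}{\dist(\theta,Z_*)},\qquad
 \max_xu_x(x,t)\leq C\|\omega(t)\|_\infty,
\end{equation}
with \(C=C(a,\omega_0)\). In a fixed neighborhood of \(Z_*\), the first bound
holds with a constant depending only on \(a\). For every closed arc \(K\)
disjoint from \(Z_*\), the length of \(\eta(t,K)\) tends to zero.
\end{theorem}

The three theorems are proved in Section~\ref{sec:long}.

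\begin{remark}[What is not proved]
Jia, Stewart, and \v Sver\'ak \cite{JSS} conjecture that generic solutions at
\(a=1\) converge to an equilibrium \(A\sin(x-x_0)\). We obtain the amplitude
bound that this conjecture requires, but not convergence. We do not claim that
the exponent in \eqref{eq:decay} is optimal, and we do not treat degenerate
zeros or nonzero mean.
\end{remark}

\subsection{Proof strategy}

Along the flow, \(\omega=\omega_0J^{1/a}\). A particle that starts at distance
\(\delta\) from a simple zero carries initial vorticity of order \(\delta\).
The interval of labels between the particle and the zero has an image of length
at most \(2\pi\), so the average of \(J\) on it is \(O(1/\delta)\). It
therefore suffices to compare \(J\) with its average, with a constant that does
not depend on the duration of the stretching.

The strain \(u_x\) solves a Riccati equation with a nonnegative nonlocal force
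\(F\). We show that \(F_{xx}\) is a local term plus a second nonnegative
quadratic form, and that the two forms together control \(F_x\). This yields a
closed differential inequality for the second spatial derivatives along each
trajectory. Up to small corrections, it implies that a positive power of \(J\)
is concave between two nearby stretching particles, which controls the
distortion away from the endpoints.

To reach the endpoints we use the natural time scale of each particle. The
Riccati equation bounds the integral of \(F\) over that time, and \(F\) bounds
the oscillation of the strain at every distance from the particle. A slow
particle near an endpoint therefore forces small distortion at the larger
scales. If there is no slow particle, the distortion is summable over the
scales. The argument applies until the time integral of the vorticity reaches a
fixed threshold. At that moment the strain of the outer particle is bounded by
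its vorticity, and the remaining amplification is a bounded factor.

\subsection{Related work}

Equation \eqref{eq:gclm} is due to Constantin, Lax, and Majda \cite{CLM} for
\(a=0\), to De Gregorio \cite{DG} for \(a=1\), and to Okamoto, Sakajo, and
Wunsch \cite{OSW} in general. The last authors proposed \(a=1\) as the
threshold for periodic blowup. Both the domain and the regularity of the data
matter. Elgindi and Jeong \cite{EJ} obtained blowup from H\"older data, and
Chen, Hou, and Huang \cite{CHH} obtained it from smooth data on the line at
\(a=1\). The support of the latter solutions expands without bound. This is the
behavior that the finite length of the circle excludes in our argument.

For vorticity of one sign, Lei, Liu, and Ren \cite{LLR} proved global
regularity at \(a=1\). For sign-changing vorticity, the long-time results that
we know are perturbative. The ground states \(A\sin(x-x_0)\) are asymptotically
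stable \cite{JSS,LLR}, and the excited states are unstable \cite{PC}. Chen
\cite{Chen21} proved \(O(1/t)\) decay for \(a>1\) close to one and a class of
data near the ground state.

The closest large-data results are those of Chen \cite{Chen25} at \(a=1\) and
of Hou, Qin, and Song \cite[Theorem~1.4]{HQS} for \(a\geq1/2\). See also
\cite{HQSline} for the line. They give global existence for odd data with one
sign on a half-period, under further conditions, and they do not state bounds
that are uniform in time. Their proofs use weighted moments centered at the
symmetry point.

We take two ideas from earlier work. The first is the positivity of \(F\),
found by Bauer, Kolev, and Preston \cite{BKP}, together with the resulting
convexity in time of \(J^{-1/(2a)}\), used by Preston \cite{Preston} and in
\cite[Lemmas~4.5 and~4.6]{HQS}. Lemma~\ref{lem:trajectory} consists of
elementary consequences of that structure. The second is the real Koebe
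principle of one-dimensional dynamics \cite[Chapter~IV]{dMvS}, by which a
one-sided condition on the Schwarzian derivative bounds interior distortion.

\subsection{Conventions and organization}

We write \(D=\partial_t+au\partial_x\), and we identify functions of \(x\) and
of \(\theta\) through \(x=\eta(t,\theta)\). Arcs are lifted to the real line.
The arc \(\lambda W\) has the same center as \(W\) and length \(\lambda|W|\).
The notation \(f\asymp g\) means \(cg\leq f\leq Cg\). In
Sections~\ref{sec:force}--\ref{sec:endpoint}, the constants \(c,C>0\) depend
only on \(a\).

Section~\ref{sec:force} treats the force and individual trajectories.
Section~\ref{sec:koebe} proves the interior distortion estimates, and
Section~\ref{sec:endpoint} extends them to the endpoints.
Section~\ref{sec:long} derives the long-time results.

\section{The force and individual trajectories}\label{sec:force}

We first record the equation for the strain and prove two properties of its
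force. We then collect the estimates that involve a single particle.

We use the local theory in \cite[Propositions~3.1 and~3.2]{HQS}. A smooth real
datum has a unique maximal smooth solution on \([0,T)\), its mean is conserved,
and \(T<\infty\) implies \(\sup_{t<T}\|\omega(t)\|_\infty=\infty\). From now on
\(a\geq1\) and Assumption~\ref{as:data} holds.

Put \(b=u_x\) and \(v_k=\widehat u(k)e^{ikx}\) for \(k\geq1\). For \(\xi>0\)
define
\[
 \Phi(\xi)=\sum_{k>\xi}v_k,\qquad \Psi(\xi)=\sum_{k>\xi}(k-\xi)v_k,
\]
and set
\[
 F=4\int_0^\infty\xi|\Phi|^2\dd\xi,\qquad G=24\int_0^\infty\xi|\Psi|^2\dd\xi .
\]
The sum-of-squares formula of \cite{BKP}, in the form of
\cite[Lemma~4.5]{HQS}, states that
\[
 -uu_{xx}-H(uHu_{xx})=2\sum_{k\geq1}(2k-1)\Bigl|\sum_{l\geq k}v_l\Bigr|^2
\]
for every real \(u\in H^2(\T)\). The right side is \(F\), and the left side is
\(H(u\omega_x)-ub_x\). Since \(\omega\) has mean zero, we also have
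\(H(\omega H\omega)=\frac12(b^2-\omega^2)\). Applying \(H\) to
\eqref{eq:gclm} gives
\begin{equation}\label{eq:riccati}
 Db=\tfrac12(b^2-\omega^2)-aF .
\end{equation}

\begin{lemma}[Derivatives and coercivity of the force]\label{lem:force}
At every point \(x\),
\begin{equation}\label{eq:force}
 F_{xx}=G-\tfrac12(b_x^2+\omega_x^2),\qquad F_x^2\leq\tfrac23FG .
\end{equation}
If \(\chi\in C_c^1((x-\ell,x+\ell))\) is real and \(\int\chi=0\), then
\begin{equation}\label{eq:coercive}
 \Bigl|\int b\chi\Bigr|+\Bigl|\int\omega\chi\Bigr|
 \leq C\ell^2\|\chi'\|_\infty\sqrt{F(x)} .
\end{equation}
\end{lemma}

\begin{proof}
Let \(U=\sum_{k\geq1}v_k\), so that \(2U_x=b-i\omega\). For \(k\leq l\), the
coefficients of \(v_k\bar v_l\) in \(F\), \(G\), and
\(\frac12(b_x^2+\omega_x^2)\) are \(2k^2\), \(2k^3(2l-k)\), and \(2k^2l^2\).
The coefficient in \(F_{xx}\) is \(-2k^2(l-k)^2\), which proves the identity.
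Since \(\Phi_x=i(\Psi+\xi\Phi)\), we have
\(F_x=8\int\xi\operatorname{Re}(i\Psi\bar\Phi)\dd\xi\). Cauchy--Schwarz gives
the inequality in \eqref{eq:force}.

For \eqref{eq:coercive}, evaluate \(\Phi\) at the point \(x\) and write
\[
 U(x+y)-U(x)=iy\,g(y),\qquad g(y)=\int_0^\infty\Phi(\xi)e^{i\xi y}\dd\xi .
\]
By Plancherel's identity, the part of \(g\) with \(\xi>1/\ell\) has squared
\(L^2(\mathbb R)\) norm at most \(C\ell F(x)\). On \(|y|\leq\ell\), the other
part varies by at most
\(2\ell\int_0^{1/\ell}\xi|\Phi|\dd\xi\leq C\sqrt{F(x)}\). Hence \(U\) is within
\(C\ell^2\sqrt{F(x)}\) of an affine function in \(L^1(x-\ell,x+\ell)\). Affine
functions integrate to zero against \(\chi'\), so an integration by parts
completes the proof.
\end{proof}

Along each trajectory define
\[
 j=J^{1/a},\qquad \tau=\int_0^tj\dd s,\qquad r=\frac j\tau,\qquad \beta=2r-b .
\]
Then \(Dj=bj\) and \(\omega=\omega_0(\theta)j\). The quantity \(1/r\) is the
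time scale of the particle.

\begin{lemma}[Individual trajectories]\label{lem:trajectory}
The following hold along every trajectory.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(b\geq0\) at time \(t\), then \(b\geq0\) on \([0,t]\), and
\((b^2+\omega^2)/j\) is nonincreasing on \([0,t]\).
\item For \(t>0\), we have \(\beta>0\),
\(D\beta=\frac12(\omega^2-\beta^2)+aF\), and \(D(1/r)=1-b/r\).
\item If \(\omega_0(\theta)\neq0\), then \(b/|\omega|\) is nonincreasing, and
\begin{equation}\label{eq:angle}
 \int_0^t|\omega|\dd s=|\omega_0|\tau\leq2\pi,\qquad
 j\leq\frac{4\pi^2}{\omega_0^2t^2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:riccati}, \(\rho=j^{-1/2}\) solves
\(D^2\rho=(\frac14\omega^2+\frac a2F)\rho\). Thus \(D\rho=-\frac12b\rho\) is
nondecreasing. Also \(D((b^2+\omega^2)/j)=-2aFb/j\). This proves (i).

The function \(S=\rho\tau\) solves the same linear equation as \(\rho\), with
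\(S(0)=0\) and \(DS(0)=1\). Therefore \(S\geq t\) and \(\beta=2DS/S>0\). The
identities in (ii) follow by differentiation. Finally,
\[
 D\frac b{|\omega|}\leq-\frac{|\omega|}2\Bigl(1+\frac{b^2}{\omega^2}\Bigr).
\]
Integrating the derivative of \(\arctan(b/|\omega|)\) gives the first bound in
\eqref{eq:angle}. The second follows from \(j=\tau^2/S^2\).
\end{proof}

\section{A Koebe principle near a simple zero}\label{sec:koebe}

This section controls the flow on an interval of labels adjacent to a zero. We
derive a second-order inequality along trajectories and then convert it into
spatial concavity.

Fix \(z\in Z\) and put \(A=|\omega_0'(z)|\). Let \(\sigma\in(0,1)\) be a small
number depending only on \(a\). It is fixed after Lemma~\ref{lem:flat}, and the
constants up to that point are independent of it. Choose \(\delta_0\in(0,1)\)
so that, for \(|\theta-z|\leq\delta_0\),
\begin{equation}\label{eq:delta}
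 \tfrac12A|\theta-z|\leq|\omega_0|\leq2A|\theta-z|,\qquad
 (\omega_0')^2+|\omega_0\omega_0''|\leq4A^2,\qquad
 |u_0'''|\leq\sigma A/\delta_0 .
\end{equation}
For \(0<\delta\leq\delta_0\), let \(I=[z,z+\delta]\) or \(I=[z-\delta,z]\), and
set
\[
 \tau_*=\frac\sigma{A\delta}.
\]
A time \(t<T\) is \emph{admissible} for \(I\) if, at that time, \(b\geq0\) at
both endpoints of \(I\) and \(\tau\leq\tau_*\) on \(I\). By
Lemma~\ref{lem:trajectory}(i), all earlier times are then admissible. We write
\[
 Y=\eta(t,I),\qquad \ell=|Y|,\qquad d(x)=\dist(x,\partial Y),\qquad
 n=\partial_x\log j,\qquad w=\frac1{\delta J}.
\]
Note that \(\int_Yw\dd x=1\).

\subsection{A second-order inequality}

\begin{lemma}\label{lem:second}
Let \(t>0\) be admissible, and suppose that
\begin{equation}\label{eq:bootstrap}
 b\geq-\frac j{6\tau_*}\qquad\text{on }[0,t]\times I .
\end{equation}
Then there are a constant \(C_1=C_1(a)\) and a continuous function
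\(\mu\geq0\) on \(Y\) such that
\begin{gather}
 b_{xx}-\tfrac34nb_x\leq-\tfrac12\mu+C_1\sigma^2w^2j/\tau_*,\qquad
 n_x+\nu n^2\leq C_1\sigma^2w^2,\label{eq:upper}\\
 n^2+(\partial_x\log r)^2\leq C\mu/r,\qquad
 |n_x|\leq C\mu/r+Cw^2,\label{eq:control}
\end{gather}
where \(\nu=\frac a2-\frac38>0\). At \(t=0\), the inequalities
\eqref{eq:upper} hold with \(\mu=0\) and without assuming
\eqref{eq:bootstrap}.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:riccati} and using \eqref{eq:force} gives
\begin{align*}
 Db_x&=(1-a)bb_x-aF_x-\omega\omega_x,\\
 Db_{xx}&=(1-2a)bb_{xx}+(1-\tfrac a2)b_x^2-aG
          +(\tfrac a2-1)\omega_x^2-\omega\omega_{xx}.
\end{align*}
Fix a label in \(I\) and use \(\tau\) as the time variable. A dot denotes
\(j^{-1}D\). Define
\[
 N=Jn=\partial_\theta\log j,\qquad M=J^2(n_x+\nu n^2)=N_\theta-(a-\nu)N^2,
\]
\[
 (B,P,Q)=j^{-1}(b,Jb_x,J^2b_{xx}),\qquad
 (f_0,f_1,f_2)=j^{-2}(F,JF_x,J^2G).
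\]
Since \(\omega=\omega_0j\), the vorticity derivatives are determined by \(N\),
\(M\), and the datum:
\begin{align*}
 V_1&:=J\omega_x/j=\omega_0'+\omega_0N,\\
 V_2&:=J^2\omega_{xx}/j
      =\omega_0''+(2-a)\omega_0'N+\omega_0\bigl(M+(1-\nu)N^2\bigr).
\end{align*}
In these variables the equations become
\begin{gather*}
 \dot N=P,\qquad \dot M=Q-\tfrac34NP,\qquad
 \dot B=-\tfrac12B^2-af_0-\tfrac12\omega_0^2,\\
 \dot P=-af_1-\omega_0V_1,\qquad
 \dot Q=(1-\tfrac a2)P^2-af_2+(\tfrac a2-1)V_1^2-\omega_0V_2 .
\end{gather*}
Initially \(N=M=0\) and \(\dot M=u_0'''\). Completing a square, we obtain
\begin{equation}\label{eq:key}
 \frac{\mathrm d}{\mathrm d\tau}\Bigl(\dot M+\frac3{32}BN^2\Bigr)
 =-\mathcal E+\mathcal R,
\end{equation}
where
\begin{align*}
 \mathcal E&=\Bigl(\frac a2-\frac7{16}\Bigr)P^2+\frac3{64}(BN-2P)^2
      +a\Bigl(f_2-\frac34Nf_1+\frac3{32}N^2f_0\Bigr),\\
 \mathcal R&=\Bigl(\frac a2-1\Bigr)V_1^2-\omega_0V_2+\frac34\omega_0NV_1
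      -\frac3{64}\omega_0^2N^2 .
\end{align*}
By \eqref{eq:force}, \(\frac9{16}f_1^2\leq4\cdot\frac3{32}f_0f_2\). The last
bracket in \(\mathcal E\) is therefore nonnegative, and
\(\mathcal E\geq P^2/16\). Put
\(\mathcal D(\tau)=\int_0^\tau\mathcal E\), a nondecreasing function.
Cauchy--Schwarz gives
\begin{equation}\label{eq:N}
 N^2\leq16\tau\mathcal D .
\end{equation}
From \eqref{eq:bootstrap} and \(\beta>0\) we have
\(-1/(6\tau)\leq B\leq2/\tau\), and hence
\[
 -\tfrac14\mathcal D\leq\tfrac3{32}BN^2\leq3\mathcal D .
\]
Let \(\mathcal I(\tau)=|u_0'''|+\int_0^\tau|\mathcal R|\). Integration of
\eqref{eq:key} yields
\[
 \dot M\leq\mathcal I-\tfrac34\mathcal D,\qquad
 |M|\leq\tau(\mathcal I+4\mathcal D).
\]
By \eqref{eq:delta}, \(|\mathcal R|\leq C(A^2+\omega_0^2N^2+\omega_0^2|M|)\),
\(|\omega_0|\tau\leq2\sigma\), and \(|u_0'''|\leq A^2\tau_*\). Consequently
\[
 \mathcal I\leq CA^2\tau_*+C\sigma^2(\mathcal I+\mathcal D).
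\]
For small \(\sigma\) this gives \(\mathcal I\leq\kappa+\frac14\mathcal D\),
where \(\kappa=C_1A^2\tau_*=C_1\sigma^2/(\delta^2\tau_*)\) and \(C_1\geq1\).
Thus
\[
 \dot M\leq\kappa-\tfrac12\mathcal D,\qquad M\leq\kappa\tau,\qquad
 |M|\leq\tau(\kappa+5\mathcal D).
\]
At fixed \(t\) we also have \(\partial_\theta\tau=\int_0^\tau N\), so
\((\partial_\theta\log\tau)^2\leq16\tau\mathcal D\). With
\(\mu=j\mathcal D/J^2\), these bounds and \eqref{eq:N} give
\eqref{eq:upper} and \eqref{eq:control}. At \(t=0\), we have \(n=0\) and
\(b_{xx}=u_0'''\leq\kappa\).
\end{proof}

\subsection{Concavity}

We now remove the hypothesis \eqref{eq:bootstrap} and absorb the errors in
\eqref{eq:upper}.

\begin{proposition}[Koebe principle]\label{pr:koebe}
At every admissible time \(t>0\), the conclusions of Lemma~\ref{lem:second}
hold, and there is a function \(\hat b\geq0\) on \(Y\) with
\begin{equation}\label{eq:bhat}
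 0\leq\hat b-b\leq C\sigma^2\frac j{\tau_*}\leq\frac r{12},\qquad
 (j^{-3/4}\hat b_x)_x\leq-\tfrac12j^{-3/4}\mu .
\end{equation}
For every arc \(X\subset Y\) and every \(x\in\frac12X\),
\begin{equation}\label{eq:harnack}
 \max_Xj\leq Cj(x),\qquad \max_X\hat b\leq C\hat b(x)\leq Cr(x),\qquad
 \int_X|\hat b_x|\leq2\osc_X\hat b .
\end{equation}
Moreover, \(|n|+w\leq C/d\) and \(|\hat b_x|\leq Cr/d\) in the interior of
\(Y\).
\end{proposition}

\begin{proof}
Consider first an admissible time at which \eqref{eq:upper} holds. Put
\(\psi(\theta)=-\sigma(\theta-z)^2/\delta^2\), \(\hat\jmath=je^\psi\), and
\(\hat n=\partial_x\log\hat\jmath\). Young's inequality gives
\[
 J^2\bigl(\hat n_x+\tfrac\nu2\hat n^2\bigr)
 =M-\tfrac\nu2N^2+(\nu-a)N\psi'+\tfrac\nu2(\psi')^2+\psi''
 \leq\frac{C\sigma^2-2\sigma}{\delta^2}\leq0 .
\]
So \(\hat\jmath^{\nu/2}\) is positive and concave on \(Y\). This proves the
first bound in \eqref{eq:harnack} and \(|\hat n|\leq C/d\). On the arc of
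radius \(d(x)\) about \(x\), we then have \(w\geq cw(x)\). Since
\(\int_Yw=1\), it follows that \(w\leq C/d\), and
\(|n|\leq|\hat n|+2w\leq C/d\).

Let \(E\geq0\) solve
\[
 -(j^{-3/4}E_x)_x=C_1\sigma^2w^2j^{1/4}/\tau_*,\qquad E|_{\partial Y}=0 .
\]
Introduce the coordinate \(\tilde x=\int j^{3/4}\dd x=\int j^{a+3/4}\dd\theta\),
and let \(\tilde d\) be the distance to \(\partial Y\) in this coordinate. The
Green function of the problem is at most \(\min\{\tilde d(x),\tilde d(y)\}\). By
concavity, \(\hat\jmath\leq\hat\jmath(y)\) on at least one side of any point
\(y\). Hence \(\tilde d(y)\leq C\delta j(y)^{a+3/4}\), and
\[
 E(x)\leq\frac{C\sigma^2}{\delta\tau_*}\int_I
 \min\{j(x),j(\theta)\}^{a+3/4}\,j(\theta)^{1/4-a}\dd\theta
 \leq C\sigma^2\frac{j(x)}{\tau_*}.
\]
The function \(\hat b=b+E\) satisfies the differential inequality in
\eqref{eq:bhat}. It is thus concave in \(\tilde x\). It is nonnegative at the
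endpoints by admissibility, and therefore on all of \(Y\). For small \(\sigma\)
we conclude that
\begin{equation}\label{eq:improved}
 b\geq-C\sigma^2j/\tau_*\geq-j/(12\tau_*).
\end{equation}
This holds at \(t=0\) and strictly improves \eqref{eq:bootstrap}. By
continuity, \eqref{eq:bootstrap} holds at all admissible times.

If \(x\in\frac12X\), the bound on \(j\) shows that both components of
\(X\setminus\{x\}\) have \(\tilde x\)-length comparable to \(j(x)^{3/4}|X|\).
The remaining assertions follow because \(\hat b\) is concave in \(\tilde x\)
and \(0\leq\hat b\leq3r\).
\end{proof}

\begin{lemma}[Interior arcs]\label{lem:interior}
Let \(t>0\) be admissible and \(4W\subset Y\). Put \(h(W)=\osc_{2W}\hat b\) and
\(r_W=\min_Wr\). Then \(r\asymp r_W\) on \(W\), and
\begin{equation}\label{eq:interior}
 \osc_W\log j\leq C\sqrt{\frac{h(W)}{r_W}},\qquad
 |W|\int_W|n_x|\leq C\frac{h(W)}{r_W}+C\int_Ww .
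\end{equation}
\end{lemma}

\begin{proof}
Test the differential inequality in \eqref{eq:bhat} against a cutoff that
equals one on \(W\) and is supported in \(2W\). By \eqref{eq:harnack},
\[
 |W|\int_W\mu\leq Ch(W)\leq Cr_W .
\]
Then \eqref{eq:control} and Cauchy--Schwarz bound the oscillations of
\(\log j\) and \(\log r\) on \(W\) by \(C\sqrt{h(W)/r_W}\leq C\). The last
assertion follows from \eqref{eq:control} and \(|W|w\leq C\).
\end{proof}

\section{Distortion up to the endpoints}\label{sec:endpoint}

Concavity allows \(J\) to decrease like a large power of \(d\) near an
endpoint. In that case \(J\) would not be controlled by its average over
labels. We exclude this behavior by using \eqref{eq:coercive} on short time
intervals.

\subsection{Slow particles}

\begin{lemma}\label{lem:window}
There is \(c_0=c_0(a)>0\) with the following property. Let \(t>0\) be
admissible, and fix a label in \(I\). If \(0\leq t-s\leq c_0/r(t)\), then
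\(s>0\), each of \(r,j,J\) changes by a factor of at most \(11/10\) between
\(s\) and \(t\), and
\begin{equation}\label{eq:budget}
 \int_s^tF\dd t'\leq Cr(t).
\end{equation}
Moreover, \(J(s)\leq2J(t)\) for all \(s\in[0,t]\).
\end{lemma}

\begin{proof}
We have \(-r/12\leq b\leq2r\). Hence \(|D(1/r)|\leq2\), \(1/r(t)\leq2t\), and
\(|D\log J|\leq2ar\). This proves the first assertions for small \(c_0\).
Since \(0<\beta\leq3r\), integrating \(aF\leq D\beta+\frac12\beta^2\) gives
\eqref{eq:budget}. Integrating \eqref{eq:improved} gives
\(\log J(s)-\log J(t)\leq C\sigma^2\).
\end{proof}

\begin{lemma}[A slow particle gives small distortion]\label{lem:flat}
There is \(R=R(a)\geq2\) such that the following holds for small \(\sigma\).
Let \(t>0\) be admissible and \(100W\subset Y\). If some
\(x_*\in Y\cap200W\) satisfies \(r(x_*)\leq R^{-1}\max_Wr\), then
\[
 \osc_W\log J\leq\tfrac12\log\tfrac{100}{99}.
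\]
\end{lemma}

\begin{proof}
Let \(\bar r=\max_{20W}r\). By Lemma~\ref{lem:interior}, \(r\asymp\bar r\) on
\(20W\). For \(s\in\mathcal S=[t-c_0/\bar r,t]\), let \(W_s\) and \(x_*(s)\) be
the positions at time \(s\) of the particles that occupy \(W\) and \(x_*\) at
time \(t\). Lemma~\ref{lem:window} gives the following facts. The length
\(|W_s|\) is within a factor \(11/10\) of \(|W|\). The arc \(16W_s\) consists
of particles that lie in \(20W\) at time \(t\), so \(r\asymp\bar r\) on it. The
point \(x_*(s)\) is within distance \(C|W|\) of \(W_s\). Finally,
\[
 \int_{\mathcal S}F(x_*(s),s)\dd s\leq C\bar r/R .
\]
On \(4W_s\), Proposition~\ref{pr:koebe} gives \(|\hat b_x|\leq C\bar r/|W|\)
and \(|\hat b-b|\leq C\sigma^2\bar r\). Take two points of \(2W_s\) and
\(0<\epsilon<1/2\). Apply \eqref{eq:coercive} at \(x_*(s)\) to the difference
of two mollifiers of radius \(\epsilon|W|\) centered at these points. The
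result is
\[
 h(W_s)\leq C(\epsilon+\sigma^2)\bar r+C\epsilon^{-2}\sqrt{F(x_*(s),s)} .
\]
With \(\gamma=\epsilon+\sigma^2+\epsilon^{-2}R^{-1/2}\), Cauchy--Schwarz yields
\[
 \int_{\mathcal S}\Bigl(h(W_s)+\osc_{W_s}b\Bigr)\dd s\leq C\gamma .
\]
There is therefore \(s\in\mathcal S\) with \(h(W_s)\leq C\gamma\bar r\). At
that time, \(\osc_{W_s}\log j\leq C\sqrt\gamma\) by \eqref{eq:interior}. Since
\(D\log j=b\), this oscillation grows by at most \(C\gamma\) between \(s\) and
\(t\). Choose first \(\epsilon\) small, and then \(R\) large and \(\sigma\)
small.
\end{proof}

From here on \(\sigma=\sigma(a)\) is fixed.

\begin{lemma}[Distortion without slow particles]\label{lem:sum}
Let \(t>0\) be admissible, and identify \(Y\) with \([0,\ell]\), starting from
either endpoint. If \(0<y\leq\ell/2\) and \(\min_{[0,y]}r\geq r(y)/K\) for some
\(K\geq1\), then \(\osc_{[0,y]}\log J\leq CK\).
\end{lemma}

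\begin{proof}
Let \(W_i=[0.99^{i+1}y,0.99^iy]\) for \(i\geq0\). The arcs \(2W_i\) lie in
\([0,2y]\) and have bounded overlap. By \eqref{eq:harnack},
\(\sum_ih(W_i)\leq Cr(y)\). Summing the second estimate in
\eqref{eq:interior} gives \(\int_0^yx|n_x|\dd x\leq CK\). Hence
\[
 \int_0^y|n|\dd x\leq y|n(y)|+\int_0^yx|n_x|\dd x\leq CK .\qedhere
\]
\end{proof}

\subsection{Comparison with the average Jacobian}

\begin{proposition}\label{pr:average}
At every admissible time,
\begin{equation}\label{eq:average}
 c\,\frac\ell\delta\sqrt{\frac{d(x)}\ell}\leq J(x)\leq C\,\frac\ell\delta,
 \qquad x\in Y .
\end{equation}
\end{proposition}

\begin{proof}
The case \(t=0\) is trivial. For \(t>0\), identify \(Y\) with \([0,\ell]\) from
either endpoint, and put \(y_i=0.99^i\ell/2\). By continuity of \(r\), there is
a least \(i_0\geq0\) with \(\min_{[0,y_{i_0}]}r\geq r(y_{i_0})/R\).
Lemma~\ref{lem:flat} applies to \([y_{i+1},y_i]\) for each \(i<i_0\), and
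Lemma~\ref{lem:sum} applies to \([0,y_{i_0}]\). Together with
\eqref{eq:harnack}, they give
\[
 cJ(\ell/2)\sqrt{d(x)/\ell}\leq J(x)\leq CJ(\ell/2).
\]
Since \(d^{-1/2}\) is integrable,
\(\delta=\int_YJ^{-1}\dd x\asymp\ell/J(\ell/2)\).
\end{proof}

We record two consequences. By \eqref{eq:average}, the labels mapped to within
distance \(y\) of an endpoint have measure at most \(C\delta\sqrt{y/\ell}\).
Thus a label at distance at least \(\epsilon\delta\) from \(\partial I\)
satisfies \(d\geq c\epsilon^2\ell\). Using \eqref{eq:average} again, and
Lemma~\ref{lem:interior} along a finite chain of arcs, we find that for such
labels
\begin{equation}\label{eq:bulk}
 J\asymp\ell/\delta,\qquad r\asymp r(\ell/2),
\end{equation}
with constants that also depend on \(\epsilon\). Next, let \(j_m,\tau_m,r_m\)
be the values at the midpoint of the label interval \(I\). Then
\begin{equation}\label{eq:middle}
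 \max_Ij\leq Cj_m,\qquad \max_I\tau\leq C\tau_m ,
\end{equation}
where the second bound is the time integral of the first.

\begin{proposition}[The threshold time]\label{pr:threshold}
Let \(t\) be admissible with \(\max_I\tau=\tau_*\). Then \(b\leq C|\omega|\) at
the endpoint of \(I\) other than \(z\).
\end{proposition}

\begin{proof}
By \eqref{eq:middle}, \(r_m\asymp j_m/\tau_*\asymp A\delta j_m\). We claim that
\(r\geq cr_m\) on \(I\). Consider the label intervals
\[
 I_1=\{\theta\in I:\tfrac12\delta\leq|\theta-z|\leq\tfrac34\delta\},\qquad
 I_2=\{\theta\in I:\epsilon\delta\leq|\theta-z|\leq2\epsilon\delta\}.
\]
At time \(t\) we have \(|\omega|\geq cA\delta j_m\) on \(I_1\) and
\(|\omega|\leq C\epsilon A\delta j_m\) on \(I_2\), with constants independent
of \(\epsilon\). Fix \(\epsilon=\epsilon(a)\) so that
\(\min_{I_1}|\omega|\geq4\max_{I_2}|\omega|\). By \eqref{eq:bulk}, both images
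have length comparable to \(\ell\), and
\(\bar r=\max_{I_1\cup I_2}r\asymp r_m\).

Let \(s\in[t-c_0/\bar r,t]\). By Lemma~\ref{lem:window}, the two images at time
\(s\) still have length comparable to \(\ell\), and \(|\eta(s,I)|\leq2\ell\).
The vorticity has one sign on \(I\), and its values on the two images differ by
at least \(cr_m\). Apply \eqref{eq:coercive} to the difference of two
nonnegative bumps of unit mass supported in these images. This gives
\(F\geq cr_m^2\) on all of \(\eta(s,I)\). For any label in \(I\) with
\(r(t)\leq\bar r\), estimate \eqref{eq:budget} now gives \(r(t)\geq cr_m\). The
claim follows.

Lemma~\ref{lem:sum}, applied to both halves of \(Y\), shows that
\(j\asymp j_m\) on \(I\). At the outer endpoint, therefore,
\(|\omega|\asymp A\delta j_m\asymp r_m\). On the other hand,
\(b\leq\hat b\leq Cr_m\) by \eqref{eq:harnack} and \eqref{eq:bulk}.
\end{proof}

\section{Long-time estimates}\label{sec:long}

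We first bound the Jacobian and the positive strain, and then deduce the
estimates on the vorticity. Take \(\delta_0\) so small that \eqref{eq:delta}
holds at every zero. In this section \(c,C\) may depend on \(\omega_0\), while
\(C_a\) depends only on \(a\).

\subsection{The Jacobian and the positive strain}

\begin{proof}[Proof of Theorem~\ref{th:flow}]
Let \(z\) be persistent on \([0,T)\), and let
\(0<\delta=|\theta-z|\leq\delta_0\). We show that
\begin{equation}\label{eq:local}
 J(t,\theta)\leq C_a/\delta\qquad(0\leq t<T).
\end{equation}
Once \(b\) is negative on a trajectory it stays negative, and \(J\) then
decreases. It is thus enough to consider times with \(b(t,\theta)\geq0\). Let
\(I\) be the interval between \(z\) and \(\theta\). If \(t\) is admissible,
\eqref{eq:local} follows from Proposition~\ref{pr:average} and
\(\ell\leq2\pi\). Otherwise there is an admissible \(t_1<t\) at which
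\(\max_I\tau=\tau_*\). Lemma~\ref{lem:trajectory}(i) and
Proposition~\ref{pr:threshold} give, at the label \(\theta\),
\[
 \omega_0^2\,j(t)\leq\frac{b^2+\omega^2}j(t_1)\leq C_a\,\omega_0^2\,j(t_1).
\]
So \eqref{eq:local} at time \(t\) follows from the bound at time \(t_1\).

If \(z\in Z\setminus Z_*\), then at some time \(t_z<T\) the strain is negative
on a neighborhood of the label \(z\). On that neighborhood \(J\) is bounded by
its maximum over \([0,t_z]\). On the remaining labels \(|\omega_0|\) is bounded
below, and Lemma~\ref{lem:trajectory}(i) gives
\(j\leq1+(u_0'/\omega_0)^2\). Hence \(J\) is bounded outside the
\(\delta_0\)-neighborhood of \(Z_*\), and
\begin{equation}\label{eq:label}
 |\omega(\eta(t,\theta),t)|\leq C\dist(\theta,Z)^{1-1/a}\qquad(0\leq t<T).
\end{equation}
Since \(a\geq1\), the continuation criterion gives \(T=\infty\).

By \eqref{eq:angle}, \(J(t,\theta)\to0\) for \(\theta\notin Z\). Dominated
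convergence shows that \(|\eta(t,K)|\to0\) for every closed set \(K\) disjoint
from \(Z_*\). This fails for \(K=\T\), so \(Z_*\neq\emptyset\). We have proved
everything except the bound on \(\max u_x\).

It suffices to prove that bound for \(t\) larger than all the times \(t_z\),
because \(\|\omega(t)\|_\infty\) is positive and continuous. Fix such a
\(t>0\) and put \(\Omega=\|\omega(t)\|_\infty\). For each \(z\in Z_*\) and each
side of \(z\), take the longest interval \(I\) for which \(t\) is admissible,
if there is one. Call their images \(Y_1,\dots,Y_p\), where \(p\leq2\#Z\).
Outside these arcs, \(b\leq C_2\Omega\). Indeed, a label there has
\(b\leq0\), or lies in the set where \(|\omega_0|\) is bounded below, or has
passed its threshold time. In the last two cases we use the monotonicity of
\(b/|\omega|\), starting from time zero or from
Proposition~\ref{pr:threshold}.

On each \(Y_i\), \eqref{eq:bhat} and \eqref{eq:middle} give
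\(\hat b-b\leq CA\delta j_m\leq C\Omega\). By \eqref{eq:harnack}, there is
\(c_1\in(0,1)\) such that
\begin{equation}\label{eq:plateau}
 b\geq2c_1\max_{Y_i}b-C\Omega\qquad\text{on }\tfrac12Y_i .
\end{equation}
For \(C_2\Omega<\lambda\leq\max b\), let \(L(\lambda)\) be the greatest length
of an arc \(Y_i\) with \(\max_{Y_i}b\geq\lambda\). We claim that, for a large
constant \(C_3\),
\begin{equation}\label{eq:doubling}
 L(c_1\lambda)\geq2L(\lambda)\qquad\text{if }C_3\Omega\leq\lambda\leq\max b .
\end{equation}
Let \(X\) be concentric with an arc realizing \(L(\lambda)\), and of length
\(\min\{4pL(\lambda),2\pi\}\). The Hilbert transform maps \(L^\infty\) to BMO,
so the mean oscillation of \(b\) on \(X\) is at most \(C\Omega\). By
\eqref{eq:plateau}, the mean of \(b\) on \(X\) is at least
\(2c_1\lambda-C\Omega\). For large \(C_3\) this is positive, so \(X\neq\T\).
Chebyshev's inequality then gives \(b>c_1\lambda>C_2\Omega\) on at least half
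of \(X\). This set has measure at least \(2pL(\lambda)\) and is covered by at
most \(p\) arcs of length at most \(L(c_1\lambda)\). This proves
\eqref{eq:doubling}. Since \(L\) takes at most \(p\) values, we conclude that
\(\max b\leq c_1^{-p}C_3\Omega\).
\end{proof}

\subsection{Completion of the long-time argument}

\begin{proof}[Proof of Theorems~\ref{th:bounded} and~\ref{th:decay}]
Global existence and uniform boundedness follow from Theorem~\ref{th:flow} and
\eqref{eq:label}. Write \(\delta=\dist(\theta,Z)\). By \eqref{eq:angle} and
\eqref{eq:label},
\begin{equation}\label{eq:two}
 |\omega(\eta(t,\theta),t)|\leq C\min\{\delta^{1-1/a},\,\delta^{-1}t^{-2}\}.
\end{equation}

Let \(a=1\), and fix a small \(\epsilon>0\). On labels with
\(\delta\geq\epsilon\), the vorticity tends to zero uniformly. Within distance
\(\epsilon\) of a zero that is not persistent, it is at most \(C\epsilon\).
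Within distance \(\epsilon\) of \(z\in Z_*\), \eqref{eq:delta} and
\eqref{eq:local} bound it by an absolute constant times \(|\omega_0'(z)|\).
Letting \(\epsilon\downarrow0\) proves the upper bound in \eqref{eq:bounded}.

Let \(a>1\). The two terms in \eqref{eq:two} agree at
\(\delta=t^{-2a/(2a-1)}\), which proves \eqref{eq:decay}. By
\eqref{eq:jacobian}, \eqref{eq:angle}, and \eqref{eq:label},
\[
 \int_0^t\|\omega(s)\|_{L^1}\dd s=\int_\T\int_0^t|\omega|J\dd s\dd\theta
 \leq C\int_\T\frac{\min\{1,t\delta^{1-1/a}\}}\delta\dd\theta
 \leq C\log(2+t).
\]

It remains to prove the lower bounds. Let \(\bar J(t)\geq1\) be the maximum of
\(J\) on \([0,t]\times\T\). Since \(\int_\T J\dd\theta=2\pi\) and
\(\tau\leq\min\{2\pi/|\omega_0|,t\bar J\}\),
\[
 2\pi t\leq\bar J^{1-1/a}\int_\T\tau\dd\theta
 \leq C\bar J^{1-1/a}\log(2+t\bar J).
\]
For large \(t\), this gives \(\log\bar J\geq ct\) when \(a=1\), and
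\(\log\bar J\geq c\log t\) when \(a>1\). The second bound in
\eqref{eq:jacobian} gives
\(\log\bar J\leq C\int_0^t\|\omega(s)\|_\infty\dd s\). This proves the
remaining inequalities in \eqref{eq:bounded} and \eqref{eq:mean-decay}.
\end{proof}

\begin{thebibliography}{HQS26b}

\bibitem[BKP16]{BKP}
M.~Bauer, B.~Kolev, and S.~C. Preston,
Geometric investigations of a vorticity model equation,
\emph{J. Differential Equations} 260 (2016), 478--516.

\bibitem[Che21]{Chen21}
J.~Chen,
On the slightly perturbed De Gregorio model on \(S^1\),
\emph{Arch. Ration. Mech. Anal.} 241 (2021), 1843--1869.

\bibitem[Che25]{Chen25}
J.~Chen,
On the regularity of the De Gregorio model for the 3D Euler equations,
\emph{J. Eur. Math. Soc.} 27 (2025), 1619--1677.

\bibitem[CHH21]{CHH}
J.~Chen, T.~Y. Hou, and D.~Huang,
On the finite time blowup of the De Gregorio model for the 3D Euler equations,
\emph{Comm. Pure Appl. Math.} 74 (2021), 1282--1350.

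\bibitem[CLM85]{CLM}
P.~Constantin, P.~D. Lax, and A.~Majda,
A simple one-dimensional model for the three-dimensional vorticity equation,
\emph{Comm. Pure Appl. Math.} 38 (1985), 715--724.

\bibitem[DG90]{DG}
S.~De Gregorio,
On a one-dimensional model for the three-dimensional vorticity equation,
\emph{J. Stat. Phys.} 59 (1990), 1251--1263.

\bibitem[EJ20]{EJ}
T.~M. Elgindi and I.-J. Jeong,
On the effects of advection and vortex stretching,
\emph{Arch. Ration. Mech. Anal.} 235 (2020), 1763--1817.

\bibitem[HQS26a]{HQS}
T.~Y. Hou, X.~Qin, and P.~Song,
The periodic generalized Constantin--Lax--Majda equation II: global regularity
and singularity formation, arXiv:2611.36523, 2026.

\bibitem[HQS26b]{HQSline}
T.~Y. Hou, X.~Qin, and P.~Song,
Self-similar singularity and global regularity for the hyper-convective
generalized Constantin--Lax--Majda equation, arXiv:2611.36100, 2026.

\bibitem[JS\v S19]{JSS}
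H.~Jia, S.~Stewart, and V.~\v Sver\'ak,
On the De Gregorio modification of the Constantin--Lax--Majda model,
\emph{Arch. Ration. Mech. Anal.} 231 (2019), 1269--1304.

\bibitem[LLR20]{LLR}
Z.~Lei, J.~Liu, and X.~Ren,
On the Constantin--Lax--Majda model with convection,
\emph{Comm. Math. Phys.} 375 (2020), 765--783.

\bibitem[LSS21]{LSS}
P.~M. Lushnikov, D.~A. Silantyev, and M.~Siegel,
Collapse versus blow-up and global existence in the generalized
Constantin--Lax--Majda equation,
\emph{J. Nonlinear Sci.} 31 (2021); arXiv:2010.01201.

\bibitem[MS93]{dMvS}
W.~de Melo and S.~van Strien,
\emph{One-Dimensional Dynamics}, Springer, Berlin, 1993.

\bibitem[OSW08]{OSW}
H.~Okamoto, T.~Sakajo, and M.~Wunsch,
On a generalization of the Constantin--Lax--Majda equation,
\emph{Nonlinearity} 21 (2008), 2447--2461.

\bibitem[PC26]{PC}
M.~M.~G. Pascual-Caballo,
On the instability of De Gregorio excited states, arXiv:2610.03287, 2026.

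\bibitem[Pre21]{Preston}
S.~C. Preston,
Solar models and McKean's breakdown theorem for the \(\mu\)CH and \(\mu\)DP
equations, arXiv:2107.11917, 2021.

\end{thebibliography}
\end{document}
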